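\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kC}{\mathfrak{C}}
\newcommand{\kF}{\mathfrak{F}}
\newcommand{\ksl}{\mathfrak{sl}}
\newcommand{\kgl}{\mathfrak{gl}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
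\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\Res}{Res}

\title[The determinant method and zero-free regions]{The determinant method and zero-free regions for Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ and $\pi'$ be cuspidal automorphic representations attached to a fibre of an algebraic family of motives over a number field. Suppose that their Galois representations have large, independent images, and that the height and conductors are at most $Q$. Both representations vary, and the ranks and the dimension of the base are arbitrary. We prove that
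\[
L(\sigma,\pi\times\pi')\neq 0,\qquad \sigma\geq 1-c_{\varepsilon}/\log Q
\]
outside $O_{\varepsilon}(Q^{\varepsilon})$ isotrivial subvarieties of the base, and that
\[
|L(\sigma,\pi\times\pi')|\geq Q^{-\varepsilon},\qquad \sigma\geq 1-Q^{-\varepsilon}
\]
outside $(\log Q)^{O(1/\varepsilon)}$ of them. The same holds for $(s-1)L(s,\pi\times\widetilde{\pi})$. No functoriality is assumed. Applications include the Rankin--Selberg $L$-functions of modular abelian surfaces.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study zeros near $s=1$ of Rankin--Selberg $L$-functions in which both factors vary. Our method applies to representations coming from algebraic families. It converts an exceptional zero into congruence restrictions on a point of the parameter space, and then counts such points by the determinant method.

Let $F$ be a number field, let $\kF_n$ be the set of unitary cuspidal automorphic representations of $\GL_n(\A_F)$, and let $\kC_{\pi}$ denote the analytic conductor. Thorner \cite{Thorner} recently proved that if $\pi'\in\kF_{n'}$ is \emph{fixed}, then for all $\varepsilon>0$ there is an ineffective $c=c(n,F,\pi',\varepsilon)>0$ such that
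\begin{equation}
\label{eqn:Thorner}
|L(\sigma,\pi\times\pi')|\geq c\,\kC_{\pi}^{-\varepsilon},\qquad \sigma\geq 1-c\,\kC_{\pi}^{-\varepsilon},\qquad \pi\in\kF_n.
\end{equation}
This extends Siegel's theorem and work of Harcos and Thorner \cite{HT}. It gives no uniformity in $\pi'$. In particular, it does not bound the residue of $L(s,\pi\times\widetilde{\pi})$, which is essentially the adjoint $L$-value at $1$. When both factors vary, the general lower bound is Brumley's \cite{Brumley}, a fixed negative power of $\kC_{\pi}\kC_{\pi'}$. Stronger results, such as those of \cite{HL,RW,TZ}, depend on known cases of functoriality. The zero-free half-planes announced in 2026 for Dirichlet and Hecke $L$-functions do not cover these $L$-functions (see \cite{Sono}), and we do not use them.

\subsection{Abelian surfaces}

Let $\mathcal{C}(Q)$ be the set of curves $X\colon y^2=f(x)$ with the following properties. The polynomial $f\in\Z[x]$ is squarefree of degree $5$ or $6$, with coefficients at most $Q$ in absolute value. The Jacobian $J_X$ has geometric endomorphism ring $\Z$. Finally, $L(s+\frac12,J_X)=L(s,\pi_X)$ for some $\pi_X\in\kF_4$ over $\Q$ with $\kC_{\pi_X}\leq Q$. Boxer, Calegari, Gee, and Pilloni \cite{BCGP} have proved modularity for a positive proportion of genus two curves over $\Q$.

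Our main result, Theorem~\ref{thm:main}, has the following consequence.

\begin{theorem}
\label{thm:surfaces}
Consider the pairs $(X,X')\in\mathcal{C}(Q)^2$ such that either $X=X'$, or $J_X$ and $J_{X'}$ are not isogenous over $\overline{\Q}$. Sort them into $\overline{\Q}$-isomorphism classes. There is an absolute constant $A$, and for each $\varepsilon\in(0,1)$ a constant $c_1=c_1(\varepsilon)>0$, such that the following hold for $Q\geq 3$.
\begin{enumerate}
\item Outside $O_{\varepsilon}(Q^{\varepsilon})$ classes, we have
\[
L(\sigma+it,\pi_X\times\pi_{X'})\neq 0,\qquad \sigma\geq 1-c_1/\log(Q(|t|+3)).
\]
\item Outside $O_{\varepsilon}((\log Q)^{A/\varepsilon})$ classes, the leading Laurent coefficient of $L(s,\pi_X\times\pi_{X'})$ at $s=1$ has absolute value at least $Q^{-\varepsilon}$.
\end{enumerate}
\end{theorem}

\subsection{Algebraic families}

Fix a prime $\ell$, a positive multiple $N$ of $\ell$, and an isomorphism $\Ql\cong\mathbb{C}$. Let $\cU$ be a closed subscheme of $\A^d$ over $\cO_F[1/N]$, with generic fibre $U$. Let $\cF$ and $\cF'$ be lisse $\Ql$-sheaves on $\cU$ of ranks $n$ and $n'$, pointwise pure of weights $w$ and $w'$. For instance, they may come from the cohomology of smooth projective schemes over $\cU$. We call these data a \emph{family}. For $z\in\cU(\FF_q)$, put
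\[
\lambda(z)=q^{-w/2}\tr(\mathrm{Frob}_z\mid\cF),\qquad \lambda'(z)=q^{-w'/2}\tr(\mathrm{Frob}_z\mid\cF').
\]
We treat two cases together. In the \emph{two-factor case}, $n,n'\geq 2$. In the \emph{diagonal case}, $n\geq 2$ and $\cF'=0$, and all conditions on primed objects are void. Put
\[
\cL(s)=\begin{cases}
L(s,\pi\times\pi')&\text{in the two-factor case,}\\
(s-1)L(s,\pi\times\widetilde{\pi})&\text{in the diagonal case.}
\end{cases}
\]

We need three definitions.
\begin{itemize}
\item A point $\tau\in U(F)$ gives a homomorphism $\mathrm{Gal}(\overline{F}/F)\to(\PGL_n\times\PGL_{n'})(\Ql)$. We call $\tau$ \emph{admissible} if the Zariski closure of the image has Lie algebra $\ks\times\ks'$, where $\ks\subset\ksl_n$ and $\ks'\subset\ksl_{n'}$ are simple and act irreducibly.
\item A representation $\pi\in\kF_n$ of conductor $\kq_{\pi}$ \emph{matches} $\tau$ if $|\lambda_{\pi}(\kp)|=|\lambda(\tau\bmod\kp)|$ for each $\kp\nmid N\kq_{\pi}$ at which $\tau$ is integral. Here $\lambda_{\pi}(\kp)$ is the normalized Hecke eigenvalue. For $\pi'\in\kF_{n'}$ we use $\lambda'$.
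\item A smooth, geometrically connected, locally closed subvariety of $U$ is \emph{isotrivial} if its geometric fundamental group has finite image in $\PGL_n\times\PGL_{n'}$. Every rational point is isotrivial.
\end{itemize}
Let $\cT(Q)$ be the set of $(\tau,\pi,\pi')$ such that $\tau$ is admissible, $\pi$ and $\pi'$ match $\tau$, and $H(\tau),\kC_{\pi},\kC_{\pi'}\leq Q$. Here $H$ is the Weil height.

\begin{theorem}
\label{thm:main}
Fix a family. There is a constant $A$, and for each $\varepsilon\in(0,1)$ a constant $c_2=c_2(\varepsilon)>0$, such that the following hold for $Q\geq 3$.
\begin{enumerate}
\item There are $O_{\varepsilon}(Q^{\varepsilon})$ isotrivial subvarieties such that if $(\tau,\pi,\pi')\in\cT(Q)$ and $\tau$ lies on none of them, then
\[
\cL(\sigma)\neq 0,\qquad \sigma\geq 1-c_2/\log Q.
\]
\item There are $O_{\varepsilon}((\log Q)^{A/\varepsilon})$ isotrivial subvarieties such that if $(\tau,\pi,\pi')\in\cT(Q)$ and $\tau$ lies on none of them, then $\cL(s)$ is entire and
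\[
|\cL(\sigma)|\geq Q^{-\varepsilon},\qquad \sigma\geq 1-Q^{-\varepsilon}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
If $\pi$ matches $\tau$, then so does $\pi\otimes|\cdot|^{it}$. In the two-factor case, we may therefore replace $Q$ by a power of itself and obtain the conclusions at $\sigma+it$ for all $|t|\leq Q$, with a single exceptional set. No self-duality is required. Nothing is assumed about the automorphy of fibres other than those being counted.
\end{remark}

\subsection{The scope of the method}

One would like to have \eqref{eqn:Thorner} uniformly for \emph{every} pair $(\pi,\pi')$. We do not prove this. Theorem~\ref{thm:main} leaves an exceptional set, and it says nothing about representations that do not come from geometry. It therefore complements \eqref{eqn:Thorner} and does not contain it.

The usual ways of showing that exceptional zeros are rare do not give Theorem~\ref{thm:main}. To compare two exceptional pairs by the arguments of Landau or Siegel, or to prove a zero density estimate by duality, one needs the analytic continuation of a fourfold tensor product $L$-function. This is why one factor is held fixed in \cite{BTZ,HuT,Thorner}. We never form an $L$-function from two different fibres. The exceptional fibres interact only through congruences between their parameters.

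\subsection*{Notation}
We normalize the absolute values of $F$ so that the product formula holds, and put $H(\tau)=\prod_v\max(1,|\tau_1|_v,\ldots,|\tau_d|_v)$ and $h=\log H$. The height $h(f)$ of a polynomial is that of its vector of coefficients. All constants may depend on the family, and further dependence is shown by subscripts. In the diagonal case, we put $\lambda_{\pi'}=0$ and $\kq_{\pi'}=\cO_F$.

\section{Strategy for Theorem~\ref{thm:main}}

\subsection{Two results from \'etale cohomology}

The first is Deligne's theorem on curves, combined with the trace formula and the Grothendieck--Ogg--Shafarevich formula. We write $\chi(C)$ for the Euler characteristic.

\begin{proposition}[{\cite[1.3.9, \S3.3, 3.4.1]{WeilII}}]
\label{prop:Deligne}
Let $C/\FF_q$ be a smooth, affine, geometrically connected curve, and let $\mathcal{H}$ be a pure lisse $\Ql$-sheaf on $C$. The identity component of its geometric monodromy group is semisimple. If $\mathcal{H}$ is tame, has weight $0$, and has no nonzero geometric coinvariants, then
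\[
\Big|\sum_{z\in C(\FF_q)}\tr(\mathrm{Frob}_z\mid\mathcal{H})\Big|\leq |\chi(C)|\operatorname{rank}(\mathcal{H})\sqrt{q}.
\]
\end{proposition}

The second lets us pass from characteristic $0$ to characteristic $p$.

\begin{proposition}[{\cite[4.7.1]{Katz}}]
\label{prop:Katz}
Let $B$ be a normal connected scheme of finite type over $\Z[1/\ell]$ whose generic point has characteristic $0$. Let $\phi\colon Y\to B$ be the complement in $\mathbb{P}^1_B$ of a divisor that is finite \'etale over $B$. If $\mathcal{H}$ is lisse on $Y$, then each $R^i\phi_!\mathcal{H}$ is lisse on $B$.
\end{proposition}

\subsection{The strategy}

For $z\in\cU(\FF_q)$, put $\Phi(z)=|\lambda(z)|^2-|\lambda'(z)|^2$.

\subsubsection*{Step 1 (Section~\ref{sec:primes})}
A zero of $\cL(s)$ close to $1$, or a small value, forces $\Phi(\tau\bmod\kp)$ to be small for most $\kp$. This already happens when $\N\kp$ is a small power of $Q$. If the Siegel-type bound fails, it happens when $\N\kp$ is a power of $\log Q$.

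\subsubsection*{Step 2 (Sections~\ref{sec:curves}, \ref{subsec:monodromy}, and \ref{subsec:classes})}
Let $Z\subset U$ contain an admissible point and fail to be isotrivial. Then $\Phi$ is small on only a small proportion of $Z(\FF_{\kp})$. This holds for most $\kp$ whose norm exceeds a fixed power of the degree and logarithmic height of $Z$.

\subsubsection*{Step 3 (Section~\ref{subsec:det})}
The exceptional points of $Z$ therefore collide unusually often modulo primes. The determinant method places them on a proper subvariety of controlled degree and height. We repeat Steps 2 and 3 until the dimension is zero.

\subsubsection*{What is new}
For entire $L(s,\pi\times\pi')$ and primes beyond a large power of $Q$, an estimate like Step 1 is \cite[Proposition~5.1]{Thorner}. The descent to smaller primes adapts arguments for Dirichlet characters in \cite{HB1,TT}. The principle that sets occupying few residue classes are small or algebraic is due to Gallagher \cite{Gallagher}, Helfgott and Venkatesh \cite{HV}, and Walsh \cite{Walsh}. We implement it with the determinants of Bombieri--Pila, Heath-Brown, and Salberger \cite{BP,HB2,Salberger}. Ellenberg, Lawrence, and Venkatesh \cite{ELV} combined the determinant method with monodromy, in a different way, to count integral points on moduli spaces. Our contribution is to apply these ideas to exceptional zeros, and to prove Step 2 with enough uniformity in $Z$ for the induction to close.

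\section{Applications}

\subsection{Abelian surfaces}

Suppose that $\cF=R^i\phi_*\Ql$ for a smooth projective morphism $\phi$ to $\cU$. Over $\mathbb{C}$, its monodromy preserves a lattice and so has determinant $\pm1$. On an isotrivial subvariety the monodromy is therefore finite. By the theorem of the fixed part \cite[\S4.1]{HodgeII}, the period map is constant there.

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Regard $f$ as a binary sextic. Let $\cU\subset\A^8_{\Z[1/2]}$ be the scheme of pairs $(f,u)$ with $u\disc(f)=1$, and let $\cF$ be the first $2$-adic cohomology of the universal curve. For $X=X'$ we use the diagonal case. For the other pairs we use the two pullbacks of $\cF$ to $\cU\times\cU$. By the preceding paragraph and Torelli's theorem, each isotrivial subvariety accounts for one isomorphism class.

The Galois image of $J_X$ is open in $\mathrm{GSp}_4(\Q_2)$ by Serre's theorem \cite{Serre}. This gives admissibility in the diagonal case. For a pair, the Lie algebra is either $\mathfrak{sp}_4\times\mathfrak{sp}_4$ or the graph of an automorphism of $\mathfrak{sp}_4$, necessarily inner. In the latter case, the two Galois representations differ by a character over a finite extension. Comparing determinants shows that this character has finite order, so $J_X$ and $J_{X'}$ are geometrically isogenous by \cite{Faltings}. Hence all our points are admissible.

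These points have height $Q^{O(1)}$. After rescaling $Q$ and $\varepsilon$, Theorem~\ref{thm:main} gives (2), and (1) for $t=0$. The representations $\pi_X$ and $\pi_{X'}$ are self-dual. For such pairs, any zero in the region in (1) is real once $c_1$ is small enough \cite[Appendix]{Humphries}; see also \cite{HuT} and \cite[\S1.2]{Thorner}.
\end{proof}

\subsection{A Brauer--Siegel type theorem}

\begin{theorem}
Suppose that every isotrivial subvariety of $U$ is a point. This holds, for example, if $\cF=R^i\phi_*\Ql$ and its period map has discrete fibres. Then, with the exception of $O_{\varepsilon}((\log Q)^{A/\varepsilon})$ points $\tau$, every $(\tau,\pi,\pi')\in\cT(Q)$ satisfies
\[
\big|\log|\cL(1)|\big|\leq\varepsilon\log Q.
\]
\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:main}(2) with the upper bound in Lemma~\ref{lem:upper}.
\end{proof}

\section{Properties of \texorpdfstring{$L$}{L}-functions}

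The function $L(s,\pi\times\pi')$ is entire unless $\pi'=\widetilde{\pi}\otimes|\cdot|^{it}$ for some real $t$. The only pole of $L(s,\pi\times\widetilde{\pi})$ is a simple pole at $s=1$. We also have $L(s,\widetilde{\pi}\times\widetilde{\pi}')=\overline{L(\overline{s},\pi\times\pi')}$. See \cite[\S4]{Thorner} for these facts.

Put $\Pi=\pi\boxplus\widetilde{\pi}'$ in the two-factor case and $\Pi=\pi$ in the diagonal case. Write
\[
\mathcal{D}(s)=L(s,\Pi\times\widetilde{\Pi})=\sum_{\ka}a(\ka)\N\ka^{-s}.
\]
In the two-factor case, $\mathcal{D}(s)=L(s,\pi\times\widetilde{\pi})L(s,\pi'\times\widetilde{\pi}')\cL(s)\overline{\cL(\overline{s})}$.

\begin{lemma}[{\cite[Lemma a]{HR}}]
\label{lem:nonneg}
The Dirichlet series $\log\mathcal{D}(s)$ has nonnegative coefficients. Its coefficient at $\kp\nmid\kq_{\pi}\kq_{\pi'}$ is $|\lambda_{\pi}(\kp)+\overline{\lambda_{\pi'}(\kp)}|^2$.
\end{lemma}

The next bound combines \cite[Lemma 3.2]{HT}, which rests on \cite{Li}, with the conductor bounds in \cite{BH} and \cite[\S4.2]{Thorner}.

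\begin{lemma}
\label{lem:upper}
Let $\kC_{\pi},\kC_{\pi'}\leq Q$. Let $M(s)$ be $\frac{s-1}{s+1}L(s,\pi\times\widetilde{\pi})$, or $L(s,\pi\times\pi')$ if this is entire. There is $c_3=c_3(n,n',F)$ such that for $j\geq 0$, $\sigma\geq 0$, and $\varepsilon>0$,
\[
M^{(j)}(\sigma+it)\ll_{j,\varepsilon}(Q(|t|+3))^{c_3\max(1-\sigma,0)+\varepsilon}.
\]
\end{lemma}

\section{Exceptional zeros and sums over small prime ideals}
\label{sec:primes}

This section applies to arbitrary cuspidal representations.

\begin{proposition}
\label{prop:primes}
There is $c_4=c_4(n,n',F)\geq 1$ with the following property. Let $\kC_{\pi},\kC_{\pi'}\leq Q$ and $16\leq\eta\leq Q$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\cL(s)$ is not entire.
\item[(b)] $\cL(s)$ has a real zero $\beta\geq 1-1/(\eta\log Q)$.
\item[(c)] $\eta=Q^{\varepsilon/4}$ with $\varepsilon\in(0,1)$, $Q$ is large in terms of $\varepsilon$, and $|\cL(\sigma)|<Q^{-\varepsilon}$ for some $\sigma\geq 1-Q^{-\varepsilon}$.
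\end{enumerate}
Then for all $2\leq x\leq Q$, with $u=\log Q/\log x$, we have
\begin{equation}
\label{eqn:degenerate}
\min\Big\{1,\sum_{\substack{x<\N\kp\leq x^2\\ \kp\nmid\kq_{\pi}\kq_{\pi'}}}\frac{(|\lambda_{\pi}(\kp)|-|\lambda_{\pi'}(\kp)|)^2}{\N\kp}\Big\}\leq c_4u\,\eta^{-1/(c_4u)}.
\end{equation}
\end{proposition}

\begin{proof}
In case (a) the sum vanishes, so assume that $\cL$ is entire. The only pole of $\mathcal{D}$ is then at $s=1$. Its order is at most $r$, where $r=2$ in the two-factor case and $r=1$ in the diagonal case. By Lemma~\ref{lem:upper}, there is a fixed integer $c_5\geq 1$ such that $\mathcal{D}(\frac12+it)\ll(Q(|t|+3))^{c_5}$. Put $\sigma_0=1+1/\log Q$ and $X=Q^{2c_5+2}$. Mellin inversion and a shift to $\mathrm{Re}(s)=\frac12$ give
\begin{equation}
\label{eqn:Mellin}
\sum_{\ka}\frac{a(\ka)}{\N\ka^{\sigma_0}}\big(1-e^{-\N\ka/X}\big)=-\Res_{s=1}\mathcal{D}(s)\Gamma(s-\sigma_0)X^{s-\sigma_0}+O(Q^{-1}).
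\end{equation}
Note that $\mathcal{D}(\sigma)\geq 1$ for $\sigma>1$. We claim that the residue is $O(\mathcal{D}(\sigma_0)/\eta)$.

In case (b), write $\mathcal{D}(s)=(\frac{s-\beta}{s-1})^rE(s)$, where $E$ is entire. Since $\beta\leq 1$, we have $|E(\sigma_0+it)|\leq\mathcal{D}(\sigma_0)$. Hence $E(s)Q^{2c_5(s-\sigma_0)}(s+2)^{-c_5}$ is $O(\mathcal{D}(\sigma_0))$ on both edges of the strip $\frac12\leq\mathrm{Re}(s)\leq\sigma_0$. By the Phragm\'en--Lindel\"of principle, this holds throughout the strip. On the disc $|s-1|\leq 1/(2\log Q)$, the function $E(s)\Gamma(s-\sigma_0)X^{s-\sigma_0}$ is therefore holomorphic and $O(\mathcal{D}(\sigma_0)\log Q)$. On the boundary circle, $(\frac{s-\beta}{s-1})^r=1+O(1/\eta)$. Integrating over this circle proves the claim.

In case (c), we first show that $|\sigma-1|\leq Q^{-\varepsilon/2}$. In the diagonal case, this follows from $\cL(\sigma)\geq\sigma-1$ for $\sigma>1$. In the two-factor case, if $\sigma>1+Q^{-\varepsilon/2}$, then Lemma~\ref{lem:upper} gives $1\leq\mathcal{D}(\sigma)\ll_{\varepsilon}Q^{3\varepsilon/2}|\cL(\sigma)|^2<Q^{-\varepsilon/2}$, which is impossible. The derivative bound in Lemma~\ref{lem:upper} now gives $|\cL(1)|\leq Q^{-\varepsilon/3}$. Expand the residue by the Leibniz rule. Every term contains a factor $\cL(1)$ or $\overline{\cL(1)}$, and the remaining factors contribute $O_{\varepsilon}(Q^{\varepsilon/20})$. The residue is thus at most $1/\eta$ in absolute value, proving the claim.

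It follows from \eqref{eqn:Mellin} that
\begin{equation}
\label{eqn:tail}
\sum_{\N\ka>X}a(\ka)\N\ka^{-\sigma_0}\ll\mathcal{D}(\sigma_0)/\eta.
\end{equation}
Let $P(s)$ be the part of $\log\mathcal{D}(s)$ supported on the prime ideals in \eqref{eqn:degenerate}, and put $P=P(\sigma_0)$. By Lemma~\ref{lem:nonneg}, the series $\mathcal{D}(s)e^{-P(s)}$ has nonnegative coefficients. Let $j=\lceil(2c_5+2)u\rceil$. For $i\geq j$, the series $P(s)^i$ is supported on ideals of norm greater than $X$. Thus \eqref{eqn:tail} implies
\[
e^{-P}\sum_{i\geq j}\frac{P^i}{i!}\ll\frac{1}{\eta}.
\]
The left side is increasing in $P$, so it is at least $\min(P,1)^j/(e\,j!)$. Therefore $\min(P,1)\ll j\eta^{-1/j}$. The sum in \eqref{eqn:degenerate} is at most $e^2P$, and $j\leq(2c_5+3)u$. This proves the proposition.
\end{proof}

\section{Frobenius traces on curves}
\label{sec:curves}

\begin{lemma}
\label{lem:sublevel}
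For $n\geq 2$, there is $\kappa_0=\kappa_0(n)\in(0,1)$ with the following property. Let $K\subset\mathrm{SU}(n)$ be a compact, connected, semisimple group acting irreducibly. For $g\in\mathrm{U}(n)$, $c\in\mathbb{R}$, and $0<y\leq 1$, the set of $k\in K$ with $\big||\tr(kg)|^2-c\big|\leq y$ has Haar measure $O_n(y^{\kappa_0})$.
\end{lemma}

\begin{proof}
There are finitely many such $K$ up to conjugacy, so fix one. We may assume that $|c|\leq n^2+1$.

By Schur orthogonality, $\psi(k)=\tr(kg)$ has mean $0$ and mean square $1$. Suppose that $|\psi|$ is constant. Then $\psi$ and $\overline{\psi}$ extend to regular functions on the complexification of $K$ with product $1$. This group is generated by additive one-parameter subgroups, so its invertible regular functions are constant. This contradicts the two mean values.

Hence the real analytic function $|\psi|^2-c$ is never identically zero. Given $(k,g,c)$, it has a nonzero directional derivative of some order $j\geq 0$ in a chart around $k$. That derivative remains bounded away from zero for nearby $(k,g,c)$. If $j\geq 1$, van der Corput's sublevel set estimate and Fubini's theorem bound the measure of our set in this neighborhood by $O(y^{1/j})$. If $j=0$, the set is empty there for small $y$. The lemma follows by compactness.
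\end{proof}

Let $C$ be a connected variety over an algebraically closed field, with a morphism to $\cU$. Write $\km(C)\subset\ksl_n\times\ksl_{n'}$ for the Lie algebra of the Zariski closure of the image of $\pi_1(C)$ in $\PGL_n\times\PGL_{n'}$. Consider the condition
\begin{equation}
\label{eqn:star}
\km(C)\text{ has no nonzero coinvariants on }\ksl_n\otimes(\Ql\oplus\kgl_{n'}).
\end{equation}

\begin{proposition}
\label{prop:curves}
There is $\kappa=\kappa(n,n')\in(0,1)$ with the following property. Let $C/\FF_q$ be a smooth, affine, geometrically connected curve with a morphism to $\cU$. Suppose that $\cF$ and $\cF'$ are tame on $C$, and that $C_{\overline{\FF}_q}$ satisfies \eqref{eqn:star}. Then for $0<y\leq 1$,
\[
\#\{z\in C(\FF_q)\colon|\Phi(z)|\leq y\}\ll_{n,n'}y^{\kappa}\#C(\FF_q)+y^{-1/\kappa}|\chi(C)|\sqrt{q}.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Deligne}, $\km=\km(C_{\overline{\FF}_q})$ is semisimple. By \eqref{eqn:star}, it acts irreducibly on $\Ql^n$. Also, none of its simple ideals projects nontrivially to both $\ksl_n$ and $\ksl_{n'}$, since such an ideal would give an invariant in $\ksl_n\otimes\kgl_{n'}$. Hence $\km\cap(\ksl_n\times 0)$ acts irreducibly on $\Ql^n$. Let $G_1$ be the corresponding connected group.

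Replace $\cF$ and $\cF'$ by their semisimplifications on $C$. This changes neither the traces nor the geometric monodromy. The arithmetic monodromy group $G\subset\PGL_n\times\PGL_{n'}$ is now reductive, and $G_1$ is normal in it. Let $K$ be a maximal compact subgroup of $G(\mathbb{C})$. After conjugation, $K\subset\mathrm{PU}(n)\times\mathrm{PU}(n')$. The group $K_1=K\cap G_1$ is a maximal compact subgroup of $G_1$. By purity, the semisimple part of each Frobenius element is conjugate into $K$, and $\Phi$ is given by the virtual character of $\kgl_n-\kgl_{n'}$.

Put $V=\kgl_n\oplus\kgl_{n'}$ and $v=\dim V$, so that $|\Phi|\leq v$ on $K$. Let $m$ be the largest odd integer not exceeding $1/y$. Define a polynomial $J$ of degree $2m-2$ by
\[
J(v\sin\theta)=\Big(\frac{\sin m\theta}{m\sin\theta}\Big)^2.
\]
For $|\xi|\leq v$ we have $0\leq J(\xi)\leq\min\{1,(v/m\xi)^2\}$, and $J(\xi)\geq 4/\pi^2$ for $|\xi|\leq y$. It therefore suffices to bound $\sum_zJ(\Phi(z))$.

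Write $J(\Phi)=\sum_{\rho}a_{\rho}\tr\rho$, where $\rho$ runs over the irreducible representations of $G$ occurring in $V^{\otimes j}$ for some $j\leq 2m$. Then $\sum|a_{\rho}|^2\leq 1$. The matrix coefficients of these $\rho$ are linearly independent, and they are polynomials of degree at most $2m$ in those of $V$. Hence $\sum(\dim\rho)^2\leq(2m+1)^{v^2}$, and $\sum|a_{\rho}|\dim\rho\ll m^{v^2/2}$.

If $\rho$ is nontrivial on the normal subgroup $G_1$, then it has no $G_1$-coinvariants. It defines a tame sheaf of weight $0$. By Proposition~\ref{prop:Deligne}, these $\rho$ contribute $O(m^{v^2/2}|\chi(C)|\sqrt{q})$ in total. At $g\in K$, the remaining terms sum to
\[
\int_{K_1}J(\Phi(kg))\,dk\leq\mathrm{vol}\{k\in K_1\colon|\Phi(kg)|\leq m^{-1/2}\}+\frac{v^2}{m}\ll m^{-\kappa_0/2}.
\]
Here we applied Lemma~\ref{lem:sublevel} to the connected lift of $K_1$ to $\mathrm{SU}(n)$, using that $K_1$ is trivial in the second factor. Since $m\asymp 1/y$, the proposition follows.
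\end{proof}

\section{Counting the exceptional points}

\begin{proposition}
\label{prop:count}
There is a constant $A_0$ with the following property. Let $16\leq\eta\leq Q$. Let $S$ be the set of $\tau$ that occur in some $(\tau,\pi,\pi')\in\cT(Q)$ satisfying \eqref{eqn:degenerate} for all $2\leq x\leq Q$. Then $S$ is covered by at most $Q^{A_0\log\log\eta/\log\eta}$ isotrivial subvarieties.
\end{proposition}

\subsection{Initial reductions}

There are $Q^{O(1)}$ points of height at most $Q$, so we may assume that $\eta$ is sufficiently large. Put
\[
\Xi=Q^{\log\log\eta/\log\eta}.
\]
Then $\Xi\geq\log Q\geq\log\eta$, and any fixed power of $\Xi$ is at most $Q$.

Call a number \emph{small} if it is at most $\Xi^{O(1)}$. Call a polynomial over $F$, in a bounded number of variables, small if its degree and its height $h$ are small. By the standard height inequalities, including Gelfond's \cite[\S1.6]{BG}, this class is closed under the following operations:
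\begin{itemize}
\item substitution, and sums and products with a small number of terms;
\item determinants of small order, and hence resultants and discriminants;
\item exact division, and passing to a factor scaled to have a coefficient equal to $1$.
\end{itemize}
The nonzero coefficients of a small polynomial are units outside a small number of primes. Suppose that $g\in F[T_1,\ldots,T_k]$ is nonconstant. A substitution $T_i\mapsto T_i+a_iT_k$ for $i<k$, with suitable integers $0\leq a_i\leq\deg g$, makes it a constant multiple of a polynomial monic in $T_k$.

Choose lattices in $\cF$ and $\cF'$, and a finite \'etale cover $\cU'\to\cU$ trivializing them modulo $\ell^2$. After enlarging $N$, the monodromy groups have no nontrivial pro-$p$ subgroups for $p\nmid N$. Hence $\cF$ and $\cF'$ are tame on every curve in $\cU$. A group of matrices congruent to $1$ modulo $\ell^2$ has connected Zariski closure, because each of its elements $g$ lies on the analytic path $\exp(t\log g)$, $t\in\Z_{\ell}$. Thus on any connected variety mapping to $\cU'$, the coinvariants of the monodromy group are those of its Lie algebra.

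We prove the following statement by descending induction on $k$, from $d$ to $0$.

\medskip
\noindent$(\mathrm{P}_k)$ \emph{After a change of coordinates in $\mathrm{SL}_d(\Z)$ with small entries, there are small polynomials $f_j\in F[T_1,\ldots,T_k,T_j]$ for $k<j\leq d$, monic in $T_j$, and a set $S_k\subset S$ on which they all vanish, such that $S\setminus S_k$ is covered by a small number of isotrivial subvarieties.}
\medskip

Statement $(\mathrm{P}_d)$ is trivial. Statement $(\mathrm{P}_0)$ proves Proposition~\ref{prop:count}, since $\#S_0\leq\prod\deg f_j$. Assume $(\mathrm{P}_k)$ with $k\geq 1$. In each coordinate system that we use, $h(\tau)\ll\log Q$ for $\tau\in S$.

\subsection{An \'etale cover}

We may assume that each $f_j$ is squarefree. The algebra $F[T_1,\ldots,T_d]/(f_j)$ is free of small rank over $F[T_1,\ldots,T_k]$. For a polynomial $g$, write the characteristic polynomial of multiplication by $g$ as $X^i\psi(X)$ with $\psi(0)\neq 0$, and put $g^*=\psi(0)$. If $g$ is small, so is $g^*$. Once $g^*$ is inverted, $X^i$ and $\psi$ are coprime. By the Cayley--Hamilton theorem,
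\begin{equation}
\label{eqn:dichotomy}
\text{where $g^*$ is invertible, $g$ is nilpotent or invertible on each connected component.}
\end{equation}

Let $u_1,\ldots,u_s$ be fixed equations for $\cU$, written in the current coordinates. Put
\[
b_0=T_k\prod_j\disc_{T_j}(f_j)\prod_iu_i^*\neq 0.
\]
Change the first $k$ coordinates so that the squarefree part $b$ of $b_0$ can be taken monic in $T_k$. Put $\delta=\disc_{T_k}(b)\neq 0$. Let $\Sigma$ consist of the primes dividing $N$, together with those at which some nonzero coefficient of $f_j$, $b$, $\delta$, or $b^{\deg b_0}/b_0$ is not a unit. Let $R$ be the ring of $\Sigma$-integers. Define
\begin{gather*}
Y=\Spec R[T_1,\ldots,T_k,1/b],\qquad B=\Spec R[T_1,\ldots,T_{k-1},1/\delta],\\
W=\Spec R[T_1,\ldots,T_d,1/b]/(f_j).
\end{gather*}
The function $b_0$ is invertible on $Y$, so $W\to Y$ is finite \'etale and $W$ is regular. By \eqref{eqn:dichotomy}, each connected component of $W$ lies in $\cU$ or is disjoint from it.

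Each $\tau\in S_k$ with $b(\tau)\neq 0$ lies on a component $Z$ of $W$ contained in $\cU$. The generic fibre $Z_F$ is smooth and connected and has a rational point, so it is geometrically connected. The number of components is small, so we may discard the points on those with $Z_F$ isotrivial. Fix one of the remaining components $Z$. Let $e$ be its degree over $Y$, and put $S_Z=S_k\cap Z(F)\neq\emptyset$.

\subsection{Monodromy}
\label{subsec:monodromy}

Put $\km=\km(Z_{\overline{F}})\neq 0$. Exchanging $\cF$ and $\cF'$ if necessary, we may assume that its projection $\km_1$ to $\ksl_n$ is nonzero. We take $\kappa$ in Proposition~\ref{prop:curves} small enough for both orderings.

\begin{lemma}
\label{lem:monodromy}
For every geometric point $a$ of $B$, each connected component of the curve $Z_a$ satisfies \eqref{eqn:star}.
\end{lemma}

\begin{proof}
We first show that $Z_{\overline{F}}$ satisfies \eqref{eqn:star}. Take $\tau\in S_Z$ as base point. The Lie algebra $\ks\times\ks'$ attached to $\tau$ normalizes $\km$. The subalgebra $\mathfrak{h}=\km_1+\ks$ of $\ksl_n$ acts irreducibly, so it is semisimple. If it were not simple, then $\Ql^n=V_1\otimes V_2$ with $V_1$ and $V_2$ nontrivial irreducible $\ks$-modules. Each $\End V_i$ would contain both the trivial and the adjoint representation of $\ks$. This gives $\dim\End_{\ks}(\Ql^n)\geq 2$, contrary to Schur's lemma. So $\mathfrak{h}$ is simple, and it equals its nonzero ideal $\km_1$. Consequently
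\[
\km\supset[\ks\times 0,\km]=[\ks,\km_1]\times 0\supset\ks\times 0.
\]
Since $\ks$ has no coinvariants on $\ksl_n$, condition \eqref{eqn:star} holds for $Z_{\overline{F}}$.

Next, let $a_0$ be a geometric generic point of $B$. We claim that $\pi_1(Y_{a_0})\to\pi_1(Y_{\overline{F}})$ is surjective. Let $Y'\to Y_{\overline{F}}$ be a connected finite \'etale Galois cover. Since $b$ is monic in $T_k$, the map $Y'\to\A^{k-1}_{\overline{F}}$ is smooth and surjective. The algebraic closure of $\overline{F}(T_1,\ldots,T_{k-1})$ in the function field of $Y'$ is therefore a Galois extension unramified along every divisor of $\A^{k-1}_{\overline{F}}$. By purity of the branch locus and the simple connectedness of affine space, this extension is trivial. So $Y'_{a_0}$ is connected, which proves the claim. It follows that $Z_{a_0}$ is connected and that $\km(Z_{a_0})=\km$.

Finally, put $Z'=Z\times_{\cU}\cU'$. Let $\mathcal{H}$ be the direct image under $Z'\to Y$ of the lisse sheaf associated with $\ksl_n\otimes(\Ql\oplus\kgl_{n'})$. Up to a Tate twist, $H^2_c(Y_a,\mathcal{H})$ is the sum of the spaces of coinvariants over the components of $Z'_a$. By our choice of $\cU'$, it vanishes exactly when all components of $Z_a$ satisfy \eqref{eqn:star}. It vanishes for $a=a_0$. Over $B$, the divisor $\{b=0\}\cup\{\infty\}$ is finite \'etale, so by Proposition~\ref{prop:Katz} it vanishes for every $a$.
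\end{proof}

\subsection{Residue classes}
\label{subsec:classes}

Choose a small $D\geq\Xi$ that bounds the degree of $W\to Y$, the quantities $\sum\deg f_j$, $\deg b$, $\deg\delta$, and $\#\Sigma$, and the heights $h(b(\tau))$ for $\tau\in S_k$. Put
\[
y=(\log\eta)^{-2d/\kappa},\qquad x=D^{c_6},
\]
where $c_6$ is a large constant depending only on $d$, $\kappa$, and $c_4$. Then $x$ is small, so $x\leq Q$. Let $\cP$ be the set of degree one primes $\kp\notin\Sigma$ with $x<\N\kp\leq x^2$. As $\eta\to\infty$, the prime ideal theorem gives
\begin{equation}
\label{eqn:Mertens}
\sum_{\kp\in\cP}\frac{1}{\N\kp}=\log 2+o(1).
\end{equation}
For $\kp\in\cP$, put $\Omega_{\kp}=\{z\in Z(\FF_{\kp})\colon|\Phi(z)|\leq y\}$. For $\tau\in S_Z$, let $\cP(\tau)$ be the set of $\kp\in\cP$ at which $\tau$ is integral and reduces to a point of $\Omega_{\kp}$.

\begin{lemma}
\label{lem:classes}
We have $\#\Omega_{\kp}\ll e\,y^{\kappa}\N\kp^k$ for $\kp\in\cP$, and $\sum_{\kp\in\cP(\tau)}\N\kp^{-1}\geq\frac12$ for $\tau\in S_Z$.
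\end{lemma}

\begin{proof}
Write $p=\N\kp$. At most $eDp^{k-1}$ points of $Z(\FF_{\kp})$ lie over $\delta=0$. For $a\in B(\FF_{\kp})$, the curve $Z_a$ is an \'etale cover of degree $e<p$ of the affine line with between $1$ and $D$ points removed. The cover is tame, so the sum of $|\chi(C)|$ over its geometric components $C$ is at most $eD$. Also $\#Z_a(\FF_{\kp})\leq ep$, and any component with a rational point is geometrically connected. Lemma~\ref{lem:monodromy} and Proposition~\ref{prop:curves} give
\[
\#\Omega_{\kp}\ll eDp^{k-1}+ep^{k-1}\big(y^{\kappa}p+y^{-1/\kappa}D\sqrt{p}\big).
\]
Since $1/y\leq D^{2d/\kappa}$ and $p>D^{c_6}$, the first assertion follows.

For the second, choose $(\tau,\pi,\pi')\in\cT(Q)$ satisfying \eqref{eqn:degenerate}. There are $O(D)$ primes at which $\tau$ is not integral, $b(\tau)$ is not a unit, or $\pi$ or $\pi'$ ramifies. They contribute $O(D/x)$ to \eqref{eqn:Mertens}. At every other $\kp\in\cP$, the point $\tau$ reduces into $Z(\FF_{\kp})$, and purity gives
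\[
|\Phi(\tau\bmod\kp)|\leq(n+n')\big||\lambda_{\pi}(\kp)|-|\lambda_{\pi'}(\kp)|\big|.
\]
We have $u=\log Q/\log x\leq\log\eta/(c_6\log\log\eta)$, so the right side of \eqref{eqn:degenerate} is at most $c_4(\log\eta)^{1-c_6/c_4}$. For large $c_6$, this is $o(y^2)$. Hence the primes with $|\Phi(\tau\bmod\kp)|>y$ contribute $o(1)$ to \eqref{eqn:Mertens}. As $\log 2>\frac12$, the lemma follows.
\end{proof}

\subsection{The determinant}
\label{subsec:det}

\begin{lemma}
\label{lem:det}
There is a small polynomial $g_Z$ that vanishes on $S_Z$ but not identically on $Z_F$.
\end{lemma}

\begin{proof}
Choose $e$ monomials in $T_{k+1},\ldots,T_d$, of degree at most $D$, that form a basis of the function field of $Z$ over $F(T_1,\ldots,T_k)$. Put $r=\lceil x^2\rceil$, and multiply them by all monomials in $T_1,\ldots,T_k$ of degree at most $r$. We obtain
\[
m=e\binom{r+k}{k}\asymp er^k
\]
monomials of degree at most $2r$, linearly independent on $Z_F$. It suffices to show that their matrix of values on $S_Z$ has rank less than $m$. Cramer's rule then gives a small linear combination vanishing on $S_Z$.

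Suppose instead that the rows belonging to $\tau^{(1)},\ldots,\tau^{(m)}\in S_Z$ have determinant $\Delta\neq 0$. Fix $\kp\in\cP$, and suppose that $\mu$ of these points reduce to the same $z\in\Omega_{\kp}$. Since $Z$ is \'etale over $\A^k_R$, its completed local ring at $z$ is $\cO_{\kp}[[t_1,\ldots,t_k]]$. The $\mu$ rows thus have the form $\sum_{\alpha}t(\tau)^{\alpha}\mathbf{v}_{\alpha}$, where each $t_i(\tau)\in\kp\cO_{\kp}$ and the vectors $\mathbf{v}_{\alpha}\in\cO_{\kp}^m$ do not depend on $\tau$. Each nonzero term in the exterior product of these rows involves $\mu$ distinct multi-indices $\alpha$. At most $\mu/2$ multi-indices have $|\alpha|<\lfloor(\mu/2)^{1/k}\rfloor$. The exterior product therefore has valuation at least $\frac14\mu^{1+1/k}-\mu$.

Let $m_{\kp}$ be the number of $i$ with $\kp\in\cP(\tau^{(i)})$. Sum over $z\in\Omega_{\kp}$, and use H\"older's inequality and Lemma~\ref{lem:classes}. For some constant $c_7>0$, we obtain
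\[
|\Delta|_{\kp}\leq\N\kp^{-\nu_{\kp}}\prod_{i=1}^m\max(1,|\tau^{(i)}|_{\kp})^{2r},\qquad \nu_{\kp}=\frac{c_7\,m_{\kp}^{1+1/k}}{(ey^{\kappa})^{1/k}\,\N\kp}-m.
\]
Here $|\tau|_v$ is the maximum over the coordinates. At the other places we use the trivial bound, which includes a factor $|m!|_v$ when $v$ is archimedean. The product formula gives
\begin{equation}
\label{eqn:upperdet}
\sum_{\kp\in\cP}\nu_{\kp}\log\N\kp\leq 2r\sum_{i=1}^mh(\tau^{(i)})+[F:\Q]\,m\log m\ll mr\log Q.
\end{equation}

On the other hand, Lemma~\ref{lem:classes} gives $\sum_{\kp}m_{\kp}/\N\kp\geq m/2$. By \eqref{eqn:Mertens} and H\"older's inequality, $\sum_{\kp}m_{\kp}^{1+1/k}/\N\kp\gg m^{1+1/k}$. Also $(m/e)^{1/k}\asymp r$ and $\sum_{\kp\in\cP}\log\N\kp\ll r$. Inserting these estimates in \eqref{eqn:upperdet}, we find that
\[
mr\,y^{-\kappa/k}\log x\ll mr\log Q.
\]
But $y^{-\kappa/k}\geq(\log\eta)^2$, while $\log Q/\log x\leq\log\eta$. For large $\eta$, this is a contradiction.
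\end{proof}

\subsection{Finishing the proof of Proposition~\ref{prop:count}}

The variety $Z_F$ is integral and $g_Z$ is nonzero on it. By \eqref{eqn:dichotomy}, $g_Z$ is invertible on the part of $Z_F$ where $g_Z^*\neq 0$. Hence $g_Z^*$ vanishes on $S_Z$.

Let $S_{k-1}$ be what remains of $S_k$ after discarding the isotrivial components. The small nonconstant polynomial
\[
g=b\prod_Zg_Z^*\in F[T_1,\ldots,T_k]
\]
vanishes on $S_{k-1}$. Change the first $k$ coordinates and rescale so that $g$ is monic in $T_k$. Put $f_k=g$, and for $j>k$ replace $f_j$ by its resultant with $g$ in the variable $T_k$. This resultant is the product of the values of $f_j$ at the roots of $g$. It is therefore monic in $T_j$ and vanishes on $S_{k-1}$, and it is small. This proves $(\mathrm{P}_{k-1})$. The induction has $d$ steps, so all exponents of $\Xi$ remain bounded. \qed

\section{Finishing the proof of Theorem~\ref{thm:main}}

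For bounded $Q$ there are boundedly many points, so we may assume that $Q$ is large in terms of $\varepsilon$.

For (1), choose a constant $\eta=\eta(\varepsilon)\geq 16$ with $A_0\log\log\eta/\log\eta\leq\varepsilon$, and put $c_2=1/\eta$. By Proposition~\ref{prop:primes}(b), any triple that violates the conclusion satisfies \eqref{eqn:degenerate}. By Proposition~\ref{prop:count}, the corresponding points lie on at most $Q^{\varepsilon}$ isotrivial subvarieties.

For (2), take $\eta=Q^{\varepsilon/4}$ and use parts (a) and (c) of Proposition~\ref{prop:primes}. The number of subvarieties is now at most
\[
Q^{A_0\log\log\eta/\log\eta}\leq(\log Q)^{4A_0/\varepsilon}.
\]
Theorem~\ref{thm:main} follows with $A=4A_0$. \qed

\end{document}
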